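\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,booktabs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\SL}{\mathit{SL}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Voronoi domains in high dimensions]{Voronoi domains in high dimensions,
the number of perfect forms and the density of lattice packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11H55, 11H31, 11F75, 52C17}
\keywords{Perfect forms, Voronoi complex, modular groups, random lattices,
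sphere packings}

\begin{abstract}
The perfect domains of rank $N$ tile the space of lattices. We determine the
size of a typical tile: outside a set of arbitrarily small measure, each one
occupies a fraction $N^{-(3/4+o(1))N^2}$ of the space. In particular there are
at least $N^{(3/4-o(1))N^2}$ perfect forms. We also show that the Voronoi
complex has at most $N^{(5/4+o(1))N^2}$ cells. The main tool is an exact law
for the barycentric coordinates of a random point of a Voronoi cell. It also
gives, for every $N\geq5$, a lattice packing of density at least
$e^{-2}N^22^{-N}$.
\end{abstract}

\maketitle

Let $N\geq3$ be an integer and let $p_N$ be the number of perfect forms of rank
$N$, up to scalars and the action of $\GL_N(\Z)$. These forms index the top
cells of the Voronoi complex, which is used in \cite{EGS,DEKM} to compute the
cohomology of modular groups and the $K$-theory of $\Z$. The densest lattice
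packing of $\R^N$ is found among them. They have been enumerated for $N\leq9$
\cite{DSV,DvW}, and already for $N=8$ the size of the complex restricted the
computations of \cite{DEKM} to its lowest degrees. The aim of this paper is to
describe the Voronoi decomposition when $N$ is large: how big its cells are, how
many there are, and how dense the associated lattices are.

Soul\'e \cite{So} proved that $\log p_N=O(N^4\log N)$ in his work on the
Vandiver conjecture. Bacher \cite{Ba} lowered this bound and showed that
$\log p_N\geq N^{1-\varepsilon}$ for large $N$. The best estimates in the
literature are due to Moshchevitin \cite{M1} and van Woerden \cite{vW}, and read
(cf.~\cite{M2})
\[
\tfrac12N^2\log N-O(N^2)\ \leq\ \log p_N\ \leq\ \tfrac52N^2\log N+O(N^2).
\]

Define the \emph{mass} $\mu(h)$ of a perfect form $h$ to be the proportion of
the space of lattices occupied by its Voronoi domain. The masses of the $p_N$
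classes add up to $1$. Our main result, Theorem~\ref{main}, is an asymptotic law
for them: apart from a set of classes of arbitrarily small total mass,
\[
\log\mu(h)=-\tfrac34N^2\log N+O(N^2\log\log N).
\]
So it takes $N^{(3/4+o(1))N^2}$ classes of perfect forms to cover any fixed
proportion $\theta\in(0,1)$ of the space (Corollary~\ref{cover}). In
Theorem~\ref{count} we obtain
\[
\tfrac34N^2\log N-O(N^2\log\log N)\ \leq\ \log p_N\ \leq\
\tfrac54N^2\log N+O(N^2),
\]
where the upper bound counts the cells of all dimensions. The constant $3/4$ is
exact for the masses. We expect it to be exact for $p_N$ as well, but we do not
prove this: a very large number of abnormally small domains is not excluded.

The proof rests on the following observation (Lemma~\ref{uniform}). Write a
random positive definite form as a combination of the vertices of the Voronoi
cell which contains it. After a suitable normalization, each coefficient has an
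explicit law which does not depend on the cell. Combined with Siegel's mean
value theorem, this also shows that some perfect lattice has packing density at
least
\[
\zeta(N)\,N(N+1)\Big(\frac{N-2}{N+2}\Big)^{N/2}2^{-N}\ \sim\ e^{-2}N^22^{-N},
\]
and that most of the mass is carried by perfect lattices of density at least
$cN^22^{-N}$ (Theorems~\ref{packing} and~\ref{typical}).

The existence of a lattice of density $cN^22^{-N}$, for an unspecified $c>0$, is
a theorem of Klartag \cite{K}. He lets an ellipsoid evolve by a Brownian motion
in a random lattice until it has of the order of $N^2$ contact points, and the
idea of weighing these contacts against Siegel's formula is his. Our argument
needs no stochastic process and gives an explicit bound in each dimension.
Averaging over one simplex at a time is analogous to the covering bound of
Coxeter, Few and Rogers \cite{CFR}. Our upper bound for $p_N$ is the volume
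argument of \cite{vW}, carried out with the exact volume of a fundamental
domain.

\smallskip
{\bfseries Organization of paper:}
Section~\ref{s1} fixes notation and states the classical results that we use.
In \S\ref{s2} we find the law of the barycentric coordinates. In \S\ref{s3} we
show that a random lattice is close to the perfect lattice attached to it. The
main theorem is proved in \S\ref{s4}. It is applied to Voronoi complexes in
\S\ref{s5}, and \S\ref{s6} deals with sphere packings.

\section{Voronoi reduction and the invariant measure}\label{s1}

\begin{nota}
We put $D=N(N+1)/2$ and $\Gamma=\GL_N(\Z)$, and $\omega$ is the volume of the
unit ball of $\R^N$. For a symmetric matrix $A$ we write $A[x]=x^tAx$ and
$\|A\|^2=\tr A^2$. For a vector $v$ we write $\hat v=vv^t$. We set
$t^+=\max(t,0)$ and $\log^+t=(\log t)^+$. Implied constants are absolute unless
a subscript says otherwise, and $N$ is assumed large in asymptotic statements.
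\end{nota}

\subsection{Perfect forms}
Let $C_N$ be the cone of positive definite symmetric matrices and let
$X_N=C_N/\R_{>0}$. The group $\Gamma$ acts by $q\cdot\gamma=\gamma^tq\gamma$.
For $h\in C_N$ let $m(h)$ be its set of minimal vectors in $\Z^N$. The form $h$
is \emph{perfect} if the $\hat v$, for $v\in m(h)$, span the $D$-dimensional
space of symmetric matrices. \emph{Perfect forms will always be scaled to have
minimum $1$.} The density of the associated packing is then
\[
\Delta(h)=2^{-N}\omega\det(h)^{-1/2}\leq1 .
\]
As $\omega\geq(2/\sqrt N)^N$, this implies $\det(h)^{1/N}\geq1/N$. The finite
group $\Aut(h)$ embeds in $\GL_N(\Z/3)$, so its order is at most $3^{N^2}$.

The \emph{perfect domain} $\sigma(h)\subset X_N$ consists of the classes of the
positive definite forms $\sum_{v\in m(h)}\lambda_v\hat v$ with $\lambda_v\geq0$.
By Voronoi's theorem \cite{Vo}, \cite[Ch.~7]{Ma}, these domains cover $X_N$,
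have disjoint interiors, and form finitely many $\Gamma$-orbits, one for each
class of perfect forms. Their faces are the \emph{Voronoi cells}.

\subsection{Masses}
For a Borel set $E\subset X_N$, let $\vol(E)$ be the measure, for
$\prod_{i\leq j}dq_{ij}$, of the set of $q\in C_N$ which lie above $E$ and
satisfy $\det q\leq1$. This is the $\GL_N(\R)$-invariant measure on $X_N$, which
is unique up to a scalar. It is therefore also preserved by the involution
$q\mapsto q^{-1}$.

Suppose that a part of $X_N$ is parametrized by an affine hyperplane not
containing $0$. Integrating along rays shows that
\begin{equation}\label{slice}
d\vol=c\,\det(q)^{-(N+1)/2}\,dq,
\end{equation}
where $dq$ is Lebesgue measure on the hyperplane and $c$ is a constant. For the
hyperplane $\{I+A:\tr A=0\}$, with the measure defined by $\|\cdot\|$, the
constant is $c=2^{-N(N-1)/4}\sqrt N/D=e^{O(N^2)}$. In that hyperplane, for
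$1/2\leq R\leq N$,
\begin{equation}\label{ball}
\int_{\|A\|\leq R}dA=(R/N)^De^{O(N^2)}.
\end{equation}

The volume of a fundamental domain for $\Gamma$ was computed by Minkowski
\cite{Mi}:
\begin{equation}\label{mink}
\mathrm v_N=\frac2{N+1}\prod_{j=2}^N\pi^{-j/2}\,\Gamma(j/2)\,\zeta(j),
\qquad\log\mathrm v_N=\tfrac14N^2\log N+O(N^2).
\end{equation}
We equip $X_N/\Gamma$ with the probability measure $\vol/\mathrm v_N$.

\begin{defi}
The \emph{mass} of a perfect form $h$ is the measure of the image of $\sigma(h)$
in $X_N/\Gamma$, that is,
\[
\mu(h)=\frac{2\vol(\sigma(h))}{|\Aut(h)|\,\mathrm v_N}.
\]
\end{defi}

\subsection{Mean values}
To $q\in C_N$ of determinant $1$ we attach the lattice $L_q=q^{-1/2}\Z^N$. If
the class of $q$ is random, then $L_q$ is, up to an isometry of $\R^N$, a Haar
random lattice of covolume $1$. For any $q\in C_N$ and $x\in\Z^N$, put
\[
V_q(x)=\omega\,q^{-1}[x]^{N/2}\det(q)^{1/2}.
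\]
This does not change when $q$ is rescaled. When $\det q=1$ it is the volume of
the ball of radius $|q^{-1/2}x|$.

We denote by $\sum'$ a sum over the pairs $\pm y$ of primitive vectors of a
lattice. We use the formulae of Siegel \cite{Si} and Rogers \cite{Ro} for
primitive vectors in the following form.

\begin{thm}[Siegel, Rogers]\label{SR}
Let $L$ be a Haar random lattice of covolume $1$ in $\R^N$, with $N\geq3$. Let
$f$ be an even bounded Borel function on $\R^N$ with bounded support and with
values in a Euclidean space. Then $\Phi=\sum'_{y\in L}f(y)$ satisfies
\[
\E\,\Phi=\frac1{2\zeta(N)}\int f,\qquad
\E\,\|\Phi-\E\,\Phi\|^2=\frac1{2\zeta(N)}\int\|f\|^2 .
\]
\end{thm}

The vector-valued statement is the scalar one applied to each coordinate. By
monotone convergence, every Borel function $f\geq0$ on $(0,\infty)$ satisfies
\begin{equation}\label{siegel}
\E\ {\sum_x}'f(V_q(x))=\frac1{2\zeta(N)}\int_0^\infty f(t)\,dt.
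\end{equation}

\section{Barycentric coordinates of a random form}\label{s2}

\subsection{Perfect simplices}
A \emph{perfect simplex} is a set $s=\{\pm v_1,\dots,\pm v_D\}$ of minimal
vectors of a perfect form such that the $\hat v_i$ are linearly independent. The
equations $h[v_i]=1$ determine this form, and we call it $h_s$. We also regard
$s$ as the simplex in $X_N$ spanned by the $\hat v_i$.

Choose a representative $h$ of each class of perfect forms. Triangulate
$\sigma(h)$ without new vertices, and number the vertices of each simplex. Let
$\Omega_h$ be the union of the open top-dimensional simplices, with the measure
$2\vol/(|\Aut(h)|\,\mathrm v_N)$, and let $\Omega$ be the disjoint union of the
$\Omega_h$. Then $\Omega$ is a probability space with $\PP(\Omega_h)=\mu(h)$,
and the map $\Omega\to X_N/\Gamma$ preserves the measure.

A point of $\Omega$ thus consists of a perfect form $h$, a perfect simplex $s$,
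and a form
\[
q=\sum_{i=1}^D\lambda_i\hat v_i,\qquad\lambda_i>0,\quad\det q=1.
\]
We consider the random variables
\[
V_i=V_q(v_i),\qquad\ell_i=\lambda_i\,q^{-1}[v_i].
\]
They satisfy $\sum_i\ell_i=\tr(q^{-1}q)=N$. The $\pm v_i$ are distinct pairs of
primitive vectors, so \eqref{siegel} gives, for $f\geq0$,
\begin{equation}\label{intensity}
\E\sum_{i=1}^Df(V_i)\leq\frac1{2\zeta(N)}\int_0^\infty f(t)\,dt .
\end{equation}

\subsection{The law of the coordinates}

\begin{lem}\label{uniform}
For each $i$, the variable $U_i=(1-\ell_i)^{(N-1)/2}$ is uniformly distributed
on $(0,1)$ and is independent of $V_i/U_i$.
\end{lem}

\begin{proof}
Fix a simplex. Neither $\ell_i$ nor $V_i$ changes when $q$ is rescaled, so we
may parametrize the simplex by the hyperplane $\sum_{j\neq i}\lambda_j=1$. Write
$q=q_0+t\hat v_i$, where $t>0$ and $q_0=\sum_{j\neq i}\lambda_j\hat v_j$. If the
$v_j$ with $j\neq i$ were contained in a hyperplane of $\R^N$, their $\hat v_j$
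would span a space of dimension at most $D-N<D-1$. Hence $q_0$ is positive
definite. With $a=q_0^{-1}[v_i]$ we have
\[
\det q=(1+ta)\det q_0,\qquad q^{-1}[v_i]=\frac a{1+ta},\qquad
1-\ell_i=\frac1{1+ta}.
\]
It follows that
\[
U_i=(1+ta)^{-(N-1)/2},\qquad V_i/U_i=\omega\,a^{N/2}\det(q_0)^{1/2}.
\]
The second quantity depends only on the simplex and on $q_0$. By \eqref{slice},
the conditional density of $t\in(0,\infty)$, given the simplex and $q_0$, is
proportional to $(1+ta)^{-(N+1)/2}$, hence to $|dU_i/dt|$. So the conditional
law of $U_i$ is uniform.
\end{proof}

\subsection{Comparison of the two lattices}
We measure the position of $h$ relative to $q^{-1}$ by a number $T>0$ and a
traceless symmetric matrix $A$. They are defined by
\[
\tau=\frac{\tr(hq)}N=\Big(\frac\omega T\Big)^{2/N},\qquad
q^{1/2}hq^{1/2}=\tau\,(I+A).
\]
Since $h[v_i]=1$, we have $\tr(hq)=\sum_i\lambda_i=\sum_i\ell_i/q^{-1}[v_i]$.
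Hence
\begin{equation}\label{T}
T^{-2/N}=\frac1N\sum_{i=1}^D\ell_i\,V_i^{-2/N}.
\end{equation}
The matrix $I+A$ is positive definite of trace $N$, so its determinant is at
most $1$. Therefore
\begin{equation}\label{density}
1\geq\Delta(h)=2^{-N}\,T\det(I+A)^{-1/2}\geq2^{-N}T.
\end{equation}
Finally, let $x\in\Z^N$ be non-zero and let $u$ be the unit vector in the
direction of $q^{-1/2}x$. The inequality $h[x]\geq1$ reads
\begin{equation}\label{admissible}
1+A[u]\geq\big(T/V_q(x)\big)^{2/N}.
\end{equation}

\begin{prop}\label{identity}
For $N\geq3$ we have
\[
\E\,T^{-2/N}=\frac{N(N+1)}{N^2-N+2}\cdot\frac1D\sum_{i=1}^D\E\,V_i^{-2/N}.
\]
\end{prop}

\begin{proof}
Put $\alpha=2/N$ and $\beta=2/(N-1)$, so that $\ell_i=1-U_i^\beta$. The
expectation of $V_i^{-\alpha}$ is finite, by \eqref{intensity} applied to
$t^{-\alpha}1_{t\leq1}$. Lemma~\ref{uniform} gives
\[
\frac{\E\,\ell_iV_i^{-\alpha}}{\E\,V_i^{-\alpha}}
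=\frac{\int_0^1(1-t^\beta)\,t^{-\alpha}\,dt}{\int_0^1t^{-\alpha}\,dt}
=\frac\beta{1-\alpha+\beta}=\frac{2N}{N^2-N+2}.
\]
Now take expectations in \eqref{T}.
\end{proof}

\section{The perfect form attached to a random lattice}\label{s3}

For $M>0$, let $P_M$ be the set of pairs of primitive vectors with
$V_q(x)\leq M$, and put $M'=M/(2\zeta(N))$. With $u$ as in \eqref{admissible},
set
\[
\Phi_k(M)=\sum_{\pm x\in P_M}(\hat u-I/N)^{\otimes k},\qquad k\geq0 .
\]
Since $\|\hat u-I/N\|\leq1$, Theorem~\ref{SR} gives
\begin{equation}\label{variance}
\E\,\Big\|\Phi_k(M)-M'\!\int(\hat u-I/N)^{\otimes k}\,du\Big\|^2\leq M',
\end{equation}
where $du$ is the uniform probability measure on the unit sphere. (The norm is
unchanged by isometries of $\R^N$.) The integral vanishes for $k=1$.

\subsection{The distance between the two lattices}
Put $R=560\log N$, and let $G\subset\Omega$ be the event
\[
N^{-2}\leq T\leq N^{12}\quad\text{and}\quad\|A\|\leq R.
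\]
By \eqref{density},
\begin{equation}\label{det}
\det(I+A)\geq N^{-4}4^{-N}\quad\text{on }G.
\end{equation}

\begin{prop}\label{good}
We have $\PP(G)=1-O(N^{-2})$.
\end{prop}

\begin{proof}
The right-hand side of \eqref{T} is a convex combination, so $T\geq\min_iV_i$.
By \eqref{intensity}, $\PP(T<N^{-2})\leq N^{-2}$.

Take $M=N^{12}$. Outside an event of probability at most $4N^{-2}$, the norm in
\eqref{variance} is at most $N\sqrt{M'}$ for $k=0,1,2,4$. Assume this, and
assume that $T\geq N^{-2}$. Write $A=\|A\|\,a$ with $a$ traceless of norm $1$,
and put $z=N\,a[u]$. Pairing with $a^{\otimes k}$ gives
\[
\Big|\frac1{M'}\sum_{P_M}z^k-\int z^k\,du\Big|\leq\frac{N^{k+1}}{\sqrt{M'}}
=O(1/N),\qquad k=0,1,2,4.
\]
For a standard Gaussian vector $\xi$ one has $\E\,a[\xi]^2=2$ and
$\E\,a[\xi]^4=12+48\tr a^4\leq60$. Dividing by the moments of $|\xi|$, we find
\[
\int z\,du=0,\qquad\int z^2\,du=\frac{2N}{N+2},\qquad\int z^4\,du\leq60 .
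\]
So the averages over $P_M$ satisfy $\langle z\rangle=O(1/N)$,
$\langle z^2\rangle\geq1$ and $\langle z^4\rangle\leq64$. H\"older's inequality
$\langle z^2\rangle^3\leq\langle|z|\rangle^2\langle z^4\rangle$ yields
$\langle|z|\rangle\geq1/8$. The average of $(-z)^+$ is then at least
$1/16-O(1/N)$, so some vector of $P_M$ has $z\leq-1/20$. For this vector,
\eqref{admissible} gives
\[
(T/M)^{2/N}\leq1-\frac{\|A\|}{20N}\leq e^{-\|A\|/(20N)}.
\]
Hence $T\leq M$ and $\|A\|\leq40\log(M/T)\leq R$.
\end{proof}

\subsection{The lengths of the minimal vectors}

\begin{lem}\label{uppertail}
We have $\E\big(1_G\log^+(T/D)\big)=O(\log\log N)$.
\end{lem}

\begin{proof}
Let $M>0$, and suppose that $G$ holds and that $T\geq eM$. By
\eqref{admissible}, $A[u]\geq2/N$ for every vector of $P_M$. As $A$ is
traceless, summing over $P_M$ gives $R\,\|\Phi_1(M)\|\geq2|P_M|/N$. So either
$|P_M|<M'/2$ or $\|\Phi_1(M)\|\geq M'/(NR)$. By \eqref{variance} for $k=0,1$ and
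Chebyshev's inequality,
\[
\PP(G,\ T\geq eM)\leq(4+N^2R^2)/M'.
\]
Thus the event that $G$ holds and $\log(T/D)\geq t$ has probability at most
$\min\big(1,O(e^{-t}\log^2N)\big)$. Integrate over $t>0$.
\end{proof}

The next statement says that the minimal vectors of $h$ are, on average, almost
as short in $L_q$ as $D$ distinct pairs of vectors can be. Put
\[
g(t)=\min\big(N,\ \log^+(t/D)\big).
\]

\begin{prop}\label{cost}
We have $\E\sum_ig(V_i)=O(D\log\log N)$.
\end{prop}

\begin{proof}
Put $\varepsilon=(\log\log N)/N$. By Proposition~\ref{good} and
Lemma~\ref{uppertail},
\[
\E\,(D/T)^{2/N}\geq\E\Big(1_G\big(1-\tfrac2N\log^+(T/D)\big)\Big)
\geq1-O(\varepsilon).
\]
Let $Y_i=(D/V_i)^{2/N}$. The factor in Proposition~\ref{identity} is $1+O(1/N)$,
so $\E\sum_i(1-Y_i)\leq O(D\varepsilon)$. On the other hand, by
\eqref{intensity},
\[
\E\sum_i(Y_i-1)^+\leq\int_0^D\big((D/t)^{2/N}-1\big)\,dt=\frac{2D}{N-2}.
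\]
Adding the two estimates gives $\E\sum_i(1-Y_i)^+=O(D\varepsilon)$. Finally
$g(V_i)\leq2N(1-Y_i)^+$, because $1-e^{-2t}\geq\min(t,1)/2$ for $t\geq0$.
\end{proof}

\section{The masses of the perfect domains}\label{s4}

\subsection{Upper bound}

\begin{prop}\label{small}
Every class $h$ satisfies
\[
\log\PP(G\cap\Omega_h)\leq-\tfrac34N^2\log N+O(N^2\log\log N).
\]
\end{prop}

\begin{proof}
The map $q\mapsto h^{1/2}qh^{1/2}$ preserves $\vol$. The matrix
$h^{1/2}qh^{1/2}/\tau$ has the same eigenvalues as $I+A$. So the image of
$G\cap\Omega_h$ consists of classes of matrices $I+B$ with $\tr B=0$,
$\|B\|\leq R$ and, by \eqref{det}, $\det(I+B)^{-(N+1)/2}\leq e^{O(N^2)}$. By
\eqref{slice} and \eqref{ball}, its volume is at most
\[
(R/N)^De^{O(N^2)}=\exp\big(-\tfrac12N^2\log N+O(N^2\log\log N)\big).
\]
Divide by $\mathrm v_N$ and use \eqref{mink}.
\end{proof}

\subsection{Lower bound}
We use a double count. A typical perfect simplex is made of short vectors for
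all the lattices in a fairly large set, while a single lattice accounts for few
simplices in this way. Fix a parameter $K\geq1$ and put $\Lambda=KD\log\log N$.

\begin{defi}
A form $p\in C_N$ of determinant $1$ \emph{sees} the perfect simplex
$s=\{\pm v_i\}$ if the following conditions hold:
\begin{enumerate}
\item[(a)] $\sum'_xw(V_p(x))\leq KD$, where $w(t)=\min(1,D^2/t^2)$;
\item[(b)] $\sum_ig(V_p(v_i))\leq\Lambda$;
\item[(c)] $e^{-2N}p^{-1}\leq h_s\leq e^{2N}p^{-1}$ as quadratic forms.
\end{enumerate}
\end{defi}

This relation is invariant under the action of $\Gamma$ on pairs $(p,s)$.

\begin{lem}\label{few}
A given form $p$ sees at most $e^{O(\Lambda)}$ perfect simplices.
\end{lem}

\begin{proof}
Call a vector $x$ \emph{short} if $V_p(x)\leq De^N$, and \emph{long} otherwise.
Suppose that $p$ sees $s$. By (b), $s$ has at most $k=\lfloor\Lambda/N\rfloor$
long pairs, and its set $J$ of short pairs satisfies
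$\prod_{J}w(V_p(x))\geq e^{-2\Lambda}$. By (a), the sum of these products over
all finite sets of primitive pairs is at most
$\exp\big(\sum'_xw(V_p(x))\big)\leq e^{KD}$. So there are at most
$e^{2\Lambda+KD}$ possibilities for $J$.

Fix $J$, and let $\mathcal H$ be the set of the forms $h_s$, where $s$ is seen
by $p$ and has $J$ as its set of short pairs. The equations $h[x]=1$ for
$\pm x\in J$ are independent, so $\mathcal H$ lies in an affine space of
dimension at most $k$. We use the operator norm relative to the Euclidean
structure $p^{-1}$. By (c), $\mathcal H$ has diameter at most $2e^{2N}$.
Comparing volumes, we see that a maximal $e^{-2N}$-separated subset
$\mathcal H_0\subset\mathcal H$ has at most $(1+4e^{4N})^k$ elements.

Each $h_s\in\mathcal H$ is within $e^{-2N}$ of some $h_0\in\mathcal H_0$, and
then $h_0\leq2h_s$ by (c). Thus the vectors of $s$ satisfy $h_0[x]\leq2$. Since
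$h_0$ has minimum $1$, at most $(1+2\sqrt2)^N\leq4^N$ vectors of $\Z^N$ satisfy
this inequality. So $J$ can be completed to $s$ in at most
$(1+4e^{4N})^k\,4^{Nk}=e^{O(\Lambda)}$ ways.
\end{proof}

Let $S$ be uniformly distributed in the ball $\|S\|\leq1/2$ of traceless
symmetric matrices, independently of the point $(h,s,q)$ of $\Omega$. Define $p$
by
\[
p^{-1}=\det(I+S)^{-1/N}\,q^{-1/2}(I+S)\,q^{-1/2}.
\]

\begin{lem}\label{many}
The form $p$ sees $s$ with probability $1-O(1/K+N^{-2})$.
\end{lem}

\begin{proof}
The lattice $L_p$ is similar to $(I+S)^{1/2}L_q$. The law of $S$ is invariant
under orthogonal conjugation, and Haar measure on lattices is invariant under
$\SL_N(\R)$. So $p$ has the same law as $q$ in $X_N/\Gamma$. By \eqref{siegel}
the sum in (a) has expectation at most $D$, and (a) fails with probability at
most $1/K$.

For (b), with $u$ as in \eqref{admissible}, we have
\[
V_p(x)=V_q(x)\,(1+S[u])^{N/2}\det(I+S)^{-1/2}.
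\]
Here $\log\det(I+S)\geq\tr S-\|S\|^2\geq-1/4$. Hence
\[
g(V_p(x))\leq g(V_q(x))+\tfrac N2\,|S[u]|+\tfrac18 .
\]
The matrix $S$ is isotropic in a space of dimension $D-1$, so
$\E\,S[u]^2\leq1/(4(D-1))$ for each fixed unit vector $u$. By
Proposition~\ref{cost}, the sum in (b) has expectation $O(D\log\log N)$. Thus
(b) fails with probability $O(1/K)$.

It remains to check that (c) holds on $G$. On this event $\tau\sim2\pi e/N$. The
eigenvalues of $I+A$ are positive with sum $N$, so any $N-1$ of them have
product at most $e$. By \eqref{det} they all lie in $[e^{-1}N^{-4}4^{-N},N]$.
Those of $\det(I+S)^{-1/N}(I+S)$ lie in $[1/2,2]$. Since
$h=\tau\,q^{-1/2}(I+A)q^{-1/2}$ and $4<e^2$, condition (c) follows for large
$N$.
\end{proof}

\begin{prop}\label{large}
There is a set of at most $\exp\big(\tfrac34N^2\log N+O(\Lambda)\big)$ classes
of perfect forms whose total mass is $1-O(1/K+N^{-2})$.
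\end{prop}

\begin{proof}
Call a point $(h,s,q)$ of $\Omega$ \emph{visible} if $p$ sees $s$ with
conditional probability at least $1/2$. By Lemma~\ref{many}, the visible points
have probability $1-O(1/K+N^{-2})$. Let $h_1,\dots,h_n$ be the representatives
for which $\Omega_h$ contains a visible point. Their total mass is as stated,
and we must bound $n$.

Choose a visible point $(h_j,s_j,q_j)$ for each $j$, and let $E_j\subset X_N$ be
the set of forms which see $s_j$. The passage from $I+S$ to $p$ is a congruence
followed by an inversion, so it preserves $\vol$. As $\det(I+S)\leq1$, formulae
\eqref{slice} and \eqref{ball} give
\[
\vol(E_j)\geq N^{-D}e^{-O(N^2)}.
\]
If $F$ is a fundamental domain for $\Gamma$, then
\[
\sum_{j=1}^n\vol(E_j)=\int_F
\#\{(j,\gamma):\ \gamma\in\Gamma/\{\pm1\},\ p\text{ sees }s_j\cdot\gamma\}\
d\vol(p).
\]
A perfect simplex determines its perfect form. So it can be written as
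$s_j\cdot\gamma$ for at most one $j$, and for at most $|\Aut(h_j)|\leq3^{N^2}$
elements $\gamma$. By Lemma~\ref{few} the integral is at most
$\mathrm v_Ne^{O(\Lambda)}$. Hence $n\leq\mathrm v_NN^De^{O(\Lambda)}$, and we
conclude with \eqref{mink}.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $\delta>0$. For $N$ large, all classes of perfect forms of rank $N$, except
for a set of total mass at most $\delta$, satisfy
\[
\log\mu(h)=-\tfrac34N^2\log N+O_\delta(N^2\log\log N).
\]
\end{thm}

\begin{proof}
The classes with $\PP(G\cap\Omega_h)<\mu(h)/2$ have total mass at most
$2(1-\PP(G))=O(N^{-2})$. All the others satisfy the upper bound, by
Proposition~\ref{small}.

Choose $K$, depending only on $\delta$, so that the $n$ classes of
Proposition~\ref{large} have total mass at least $1-\delta/3$ for large $N$.
Those among them with $\mu(h)<\delta/(3n)$ have total mass at most $\delta/3$.
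The remaining ones satisfy the lower bound.
\end{proof}

\begin{cor}\label{cover}
Let $0<\theta<1$, and let $n_N(\theta)$ be the least number of perfect domains
whose images cover a proportion at least $\theta$ of $X_N/\Gamma$. Then
\[
\log n_N(\theta)=\tfrac34N^2\log N+O_\theta(N^2\log\log N).
\]
\end{cor}

\begin{proof}
For $\delta=1-\theta$, the non-exceptional classes of Theorem~\ref{main} have
total mass between $\theta$ and $1$. This gives the upper bound. For
$\delta=\theta/2$, any set of classes of total mass at least $\theta$ contains
non-exceptional classes of total mass at least $\theta/2$. This gives the lower
bound.
\end{proof}

\section{Application to the Voronoi complexes}\label{s5}

Let $c_N$ be the number of $\Gamma$-orbits of Voronoi cells in $X_N$, of all
dimensions.

\begin{thm}\label{count}
We have
\[
\tfrac34N^2\log N-O(N^2\log\log N)\leq\log p_N\leq\log c_N
\leq\tfrac54N^2\log N+O(N^2).
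\]
\end{thm}

\begin{proof}
The lower bound holds because $p_N\geq n_N(1/2)$.

For the upper bound, let $\Pi(h)$ be the convex hull of $0$ and the $\hat v$ for
$v\in m(h)$. Let $\nu(h)$ be $D!$ times its measure for
$\prod_{i\leq j}dq_{ij}$. For $q\in\Pi(h)$ we have
\[
\det(q)^{1/N}\leq N\det(hq)^{1/N}\leq\tr(hq)\leq1 .
\]
So $\nu(h)\leq D!\,\vol(\sigma(h))\leq D!\,3^{N^2}\mathrm v_N\,\mu(h)$. Summing
over the classes gives
\begin{equation}\label{nu}
\sum_h\nu(h)\leq D!\,3^{N^2}\mathrm v_N
=\exp\big(\tfrac54N^2\log N+O(N^2)\big).
\end{equation}
The $\hat v$ have integer entries, so the triangulation of $\sigma(h)$ has at
most $\nu(h)$ top-dimensional simplices. Every face of $\sigma(h)$ contains a
face of the same dimension of one of these simplices, and is determined by it.
Hence $\sigma(h)$ has at most $2^D\nu(h)$ faces, and the result follows from
\eqref{nu}.
\end{proof}

The Voronoi complex $\mathrm{Vor}_{\SL_N(\Z)}$ has one generator for each
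$\SL_N(\Z)$-orbit of cells whose orientation is preserved by the stabilizer. Its
differential sends a cell to a signed sum of facets. After the primes at most
$N+1$ are inverted, its homology is the cohomology of $\SL_N(\Z)$ in
complementary degrees \cite{EGS,DEKM}.

\begin{cor}
The top term of $\mathrm{Vor}_{\SL_N(\Z)}$ has rank at least
$N^{(3/4-o(1))N^2}$. The total rank of this complex, and the logarithm of the
order of the torsion of each of its homology groups, are at most
$N^{(5/4+o(1))N^2}$.
\end{cor}

\begin{proof}
The connected group $\SL_N(\R)$ preserves the orientation of $X_N$, so every
orbit of perfect domains gives a generator. There are at most $2c_N$ generators
in all. For the torsion we argue as in \cite{So}. The torsion of a homology
group embeds in that of the cokernel of the incoming differential, whose order
divides any non-zero minor of maximal size. Each column of the differential has
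Euclidean norm at most $2^D\max_h\nu(h)=e^{O(N^2\log N)}$. Hadamard's inequality
completes the proof.
\end{proof}

\section{Application to sphere packings}\label{s6}

The results of this section use only \S\S\ref{s1}--\ref{s2}, except for the last
assertion of Theorem~\ref{typical}.

\begin{thm}\label{packing}
For every $N\geq3$ there is a perfect form $h$ of rank $N$ with
\[
\Delta(h)\geq\zeta(N)\,N(N+1)\Big(\frac{N-2}{N+2}\Big)^{N/2}2^{-N}.
\]
For $N\geq5$ this is at least $e^{-2}N^22^{-N}$.
\end{thm}

\begin{proof}
Put $M=2\zeta(N)D=\zeta(N)N(N+1)$. Applying \eqref{intensity} to the function
$(t^{-2/N}-M^{-2/N})^+$, we get
\[
\frac1D\sum_i\E\,V_i^{-2/N}\leq\frac1M\int_0^Mt^{-2/N}\,dt
=\frac N{N-2}\,M^{-2/N}.
\]
Since $N^2(N+1)\leq(N^2-N+2)(N+2)$, Proposition~\ref{identity} gives
\[
\E\,T^{-2/N}\leq\frac{N+2}{N-2}\,M^{-2/N}.
\]
So $T\geq M\big(\frac{N-2}{N+2}\big)^{N/2}$ at some point of $\Omega$, and
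\eqref{density} proves the first assertion. The second one holds because, for
$N\geq5$,
\[
\frac N2\log\frac{N+2}{N-2}\leq2+\frac8{3(N^2-4)}\leq2+\frac1{N+1}
\leq2+\log\frac{N+1}N. \qedhere
\]
\end{proof}

A density of at least this order is the rule among perfect forms, when they are
weighted by mass.

\begin{thm}\label{typical}
For $N\geq5$ and $0<c<1$, the classes of perfect forms with
$\Delta(h)<cD\,2^{-N}$ have total mass $O(1/\log(1/c))$. In particular there is
a constant $c_0>0$ such that at least $N^{(3/4-o(1))N^2}$ classes of perfect
forms have density at least $c_0N^22^{-N}$.
\end{thm}

\begin{proof}
Put $\varphi(t)=\big((D/t)^{2/N}-1\big)^+$. By \eqref{T} and the relation
$\sum_i\ell_i=N$,
\[
2\log^+(D/T)\leq N\varphi(T)\leq\sum_i\ell_i\,\varphi(V_i).
\]
We have $\ell_i\leq\frac2{N-1}\log(1/U_i)$, so Lemma~\ref{uniform} gives
$\E\sum_i\ell_i^2\leq8D/(N-1)^2$. By \eqref{intensity},
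\[
\E\sum_i\varphi(V_i)^2\leq\int_0^D\varphi(t)^2\,dt=\frac{8D}{(N-2)(N-4)}.
\]
Both bounds are $O(1)$, so the Cauchy--Schwarz inequality yields
$\E\log^+(D/T)=O(1)$. Therefore $\PP(T<cD)=O(1/\log(1/c))$. By \eqref{density},
this event contains $\Omega_h$ whenever $\Delta(h)<cD\,2^{-N}$. This proves the
first assertion.

Now fix $c$ so small that the remaining classes have total mass at least $1/2$.
Their number is at least $n_N(1/2)$, and Corollary~\ref{cover} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} R.~Bacher. On the number of perfect lattices.
\emph{J. Th\'eor. Nombres Bordeaux}, 30(3):917--945, 2018.

\bibitem{CFR} H.~S.~M.~Coxeter, L.~Few, and C.~A.~Rogers. Covering space with
equal spheres. \emph{Mathematika}, 6:147--157, 1959.

\bibitem{DEKM} M.~Dutour Sikiri\'c, P.~Elbaz-Vincent, A.~Kupers, and
J.~Martinet. Voronoi complexes in higher dimensions, cohomology of $GL_N(\Z)$
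for $N\geq8$ and the triviality of $K_8(\Z)$. arXiv preprint, 2019.

\bibitem{DSV} M.~Dutour Sikiri\'c, A.~Sch\"urmann, and F.~Vallentin.
Classification of eight-dimensional perfect forms.
\emph{Electron. Res. Announc. Amer. Math. Soc.}, 13:21--32, 2007.

\bibitem{DvW} M.~Dutour Sikiri\'c and W.~van Woerden. The lattice packing
problem in dimension 9 by Voronoi's algorithm. arXiv:2508.20719, 2025.

\bibitem{EGS} P.~Elbaz-Vincent, H.~Gangl, and C.~Soul\'e. Perfect forms,
K-theory and the cohomology of modular groups. \emph{Adv. Math.},
245:587--624, 2013.

\bibitem{K} B.~Klartag. Lattice packing of spheres in high dimensions using a
stochastically evolving ellipsoid. arXiv:2504.05042, 2025.

\bibitem{Ma} J.~Martinet. \emph{Perfect lattices in Euclidean spaces}.
Grundlehren Math. Wiss. 327. Springer, 2003.

\bibitem{Mi} H.~Minkowski. Diskontinuit\"atsbereich f\"ur arithmetische
\"Aquivalenz. \emph{J. Reine Angew. Math.}, 129:220--274, 1905.

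\bibitem{M1} N.~Moshchevitin. On the number of perfect positive definite
quadratic forms. arXiv:2607.04239, 2026.

\bibitem{M2} N.~Moshchevitin. On eutactic forms. arXiv:2610.07375, 2026.

\bibitem{Ro} C.~A.~Rogers. Mean values over the space of lattices.
\emph{Acta Math.}, 94:249--287, 1955.

\bibitem{Si} C.~L.~Siegel. A mean value theorem in geometry of numbers.
\emph{Ann. of Math. (2)}, 46:340--347, 1945.

\bibitem{So} C.~Soul\'e. Perfect forms and the Vandiver conjecture.
\emph{J. Reine Angew. Math.}, 517:209--221, 1999.

\bibitem{vW} W.~P.~J.~van Woerden. An upper bound on the number of perfect
quadratic forms. \emph{Adv. Math.}, 365, 2020. arXiv:1901.04807.

\bibitem{Vo} G.~Voronoi. Nouvelles applications des param\`etres continus \`a la
th\'eorie des formes quadratiques, I. \emph{J. Reine Angew. Math.},
133:97--178, 1908.

\end{thebibliography}

\end{document}
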